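\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{thmM0}{Theorem M0}
\newtheorem*{thmM1}{Theorem M1}
\newtheorem*{thmM2}{Theorem M2}
\newtheorem*{thmM3}{Theorem M3}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\g}{\mathbf g}
\newcommand{\m}{\mathbf m}
\newcommand{\D}{\mathbf D}
\newcommand{\Rm}{\mathbf R}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\MM}{\mathcal M}
\newcommand{\II}{\mathcal I}
\newcommand{\KK}{\mathcal K}
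\newcommand{\WW}{\mathcal W}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\lb}{\underline\ell}
\newcommand{\ab}{\underline\alpha}
\newcommand{\bb}{\underline\beta}
\newcommand{\gao}{\mathring\gamma}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Bondi uniqueness in external regions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1962, Bondi, van der Burg and Metzner \cite{BBM} and Sachs \cite{Sachs} showed, at the level of formal series in $1/r$, that the gravitational field on one outgoing null cone and the news function at later retarded times determine the field at these later times. This evolution problem is ill-posed. We prove that its solutions are nevertheless unique near null infinity, without analyticity and without any asymptotic expansion. The news may be arbitrarily large, the metric may approach Minkowski at an arbitrarily slow polynomial rate, and the data need only be known in an arbitrarily small solid angle. Close to Schwarzschild, the data on the whole sphere determine the metric down to any radius larger than that of the photon sphere. The proof combines a Carleman estimate for the curvature with a linearization like the one with which Shen \cite{Shen} proved Kerr stability in external regions.

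\medskip
\noindent\textbf{Keywords.} Bondi--Sachs problem, Bondi news, Newman--Unti gauge, Linearization procedure, $r^p$--weighted estimates, Unique continuation
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Einstein vacuum equations and the Bondi--Sachs problem}

Far from an isolated source, the gravitational field solves
\begin{equation}\label{EVE}
\Ric(\g)=0 .
\end{equation}
Following \cite{BBM,Sachs}, one describes it on a family of outgoing null cones $C_u$. We use the gauge of Newman and Unti \cite{NU}, in which $r$ is an affine parameter along the generators of these cones:
\begin{equation}\label{NU}
\g=-V\,du^2-2\,du\,dr+\gamma_{AB}(d\theta^A-b^Adu)(d\theta^B-b^Bdu).
\end{equation}
Let $\gao$ be the unit round metric. In the classical theory, the coefficients of \eqref{NU} are expanded in powers of $1/r$, with
\[
\gamma=r^2\gao+r\,C(u,\theta)+\dots .
\]
The trace-free part of $\pr_uC$ is the \emph{Bondi news}. It is the waveform recorded by distant observers.

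A central conclusion of \cite{BBM,Sachs} is that all the coefficients of the expansion are determined for $u\geq u_0$ by the news and by the field on $C_{u_0}$. The latter consists of the conformal metric of the cone, the mass aspect and the angular momentum aspect. In this formal sense, whatever happens in the source is announced by the news.

\subsection{The uniqueness problem}

\begin{problem}[Bondi uniqueness]\label{problem}
Let two asymptotically flat solutions of \eqref{EVE} of the form \eqref{NU} agree on $C_{u_0}$ and have the same news for $u_0\leq u<u_1$. Do they agree near null infinity for $u_0\leq u<u_1$?
\end{problem}

The cone $C_{u_0}$ and null infinity bound two wedges. In the wedge $u\leq u_0$, one has a well-posed backward characteristic problem. The wedge $u\geq u_0$ lies outside the domain of dependence of the data. Problem \ref{problem} is thus a question of unique continuation from a characteristic boundary at infinity. For wave operators with smooth coefficients, unique continuation can fail \cite{Alinhac}. Moreover, null infinity is not expected to be smooth for physical systems \cite{Chr,Kehr}, so that even the formal series need not exist.

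\subsection{Previous works}

The formal theory was extended to polyhomogeneous series in \cite{CMS}, and recently to all dimensions and topologies in \cite{MS}. Friedrich \cite{Fri} treated metrics which are analytic up to null infinity. For metrics which are smooth up to null infinity, the well-posed wedge was treated in \cite{Kannar,HVZ}. For the flat wave equation, uniqueness theorems for radiation fields go back to Friedlander \cite{Friedlander}.

At finite distance, unique continuation for \eqref{EVE} and for its Killing fields was proved by Alexakis \cite{Alexakis}, Alexakis, Ionescu and Klainerman \cite{AIK}, and Ionescu and Klainerman \cite{IK}. Holzegel and Shao \cite{HS} proved unique continuation from the conformal boundary when the cosmological constant is negative.

The works closest to ours are the following.
\begin{itemize}
\item Alexakis, Schlue and Shao \cite{ASS} proved unique continuation from infinity for linear waves. They assume vanishing to infinite order, in all directions, on parts of both null infinities. Their theorems with polynomial vanishing require potentials of size $O(r^{-1-\eta})$ at null infinity, whereas the curvature of a radiating metric has size $r^{-1}$.
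\item Alexakis and Schlue \cite{AS} used these estimates to show that a spacetime \emph{without} radiation is stationary near infinity, if it has a full expansion at null infinity. See \cite{Toala} for the Einstein--Maxwell equations.
\end{itemize}
To our knowledge, Problem \ref{problem} has remained open for radiating metrics outside the analytic class.

\subsection{Rough version of the main theorem}

The precise form of the following statement is Theorem \ref{main}.

\begin{theorem}[Main theorem, first version]\label{rough}
Let $\delta>0$. Let $\g$ and $\g'$ be vacuum metrics of the form \eqref{NU}, defined for $u_0\leq u<u_1$, $r>R_0$ and $\theta$ in an open set $\WW\subset\Sp$. Assume that they differ from Minkowski by $O(r^{-\delta})$, together with finitely many derivatives, that they agree on $C_{u_0}$, and that they have the same news. Then:
\begin{itemize}
\item $\g=\g'$ in a neighborhood of the part $[u_0,u_1)\times\WW$ of null infinity;
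\item if $\WW=\Sp$, $u_1=\infty$, and $\g$ is close to the Schwarzschild metric of mass $M\geq0$ in $\{r\geq R\}$ for some $R>3M$, then $\g=\g'$ in the whole region $\{r>R\}$.
\end{itemize}
\end{theorem}

\begin{remark}
The first statement answers Problem \ref{problem}. It requires no smallness and no peeling. We prove uniqueness only: we make no claim about existence for given data, nor about the region $r\leq3M$.
\end{remark}

Our argument shares some features with the proof of Kerr stability in external regions by Shen \cite{Shen}. There, a reference solution is subtracted after an identification of null coordinates. The linearized curvature is estimated by the $r^p$--method of Dafermos and Rodnianski \cite{DR}, and the terms created by the reference solution are absorbed because $r$ is large. The connection is recovered by transport equations, with no more derivatives than the curvature. As there, we subtract a reference solution and recover the connection by transport. Our proof has the following further ingredients.
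\begin{enumerate}
\item The reference solution is an arbitrary radiating metric. To make its contribution small, we boost the frame by the factor $r^{1/2}$. The natural derivatives become $\pr_u$, $r\pr_r$ and $r^{-1/2}$ times the rotations. These are the edge-b vectorfields of Hintz and Vasy \cite{HV}.
\item We use the linearized Bianchi pairs, as in Bondi's algorithm, to show that the difference of the two metrics decays at a large but \emph{fixed} polynomial rate.
\item We multiply the weight $r^p$ by $e^{-2\lambda f}$, where $f=r^{-1/2}+c(u-u_0+\kappa(\theta))$. The positive angular bulk term of the $r^p$--method then yields an estimate which is uniform as $\lambda\to\infty$, that is, a Carleman estimate. The function $\kappa$ localizes it in angle.
\end{enumerate}
The coupling of a Carleman estimate for the curvature with transport equations for the connection is taken from \cite{Alexakis,AIK,IK}.

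\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{secprel} introduces the frame, the schematic notation and the linearized equations.
\item Section \ref{secmain} states the main theorem and derives it from four intermediate results, Theorems M0--M3.
\item Section \ref{secM0} compares the two metrics on the initial cone.
\item Section \ref{secM1} improves the decay of their difference.
\item Section \ref{secM2} proves the weighted estimate and uniqueness near null infinity.
\item Section \ref{secM3} extends the equality towards the photon sphere.
\end{itemize}

\section{Preliminaries}\label{secprel}

\subsection{Geometric set-up}

\subsubsection{Admissible metrics}
Fix $-\infty<u_0<u_1\leq\infty$, $R_0>0$ and an open set $\WW\subset\Sp$. We set
\[
\II:=[u_0,u_1)\times\WW,\qquad \MM:=\II\times(R_0,\infty),\qquad y:=\log r .
\]
Let $\Omega_1,\Omega_2,\Omega_3$ be the rotation vectorfields, and let $Z$ stand for any of $\pr_u$, $r\pr_r$, $\Omega_i$. We write $\phi=O_n(r^{-a})$ if $r^a|Z^I\phi|$ is bounded on $\KK\times[R_0+1,\infty)$ for all $|I|\leq n$ and all compact $\KK\subset\II$. Tensors on $\Sp$ are measured through their components in $\mathbb R^3$.

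\begin{definition}\label{admissible}
A smooth solution $\g$ of \eqref{EVE} on $\MM$ of the form \eqref{NU} is $(\delta,K)$--admissible if
\begin{equation}\label{adm}
V-1,\quad rb,\quad r^{-2}\gamma-\gao\ =\ O_K(r^{-\delta}).
\end{equation}
Two such metrics have the same news if, at each point of $\II$, the $\gao$--trace-free part of $r^{-1}\pr_u(\gamma-\gamma')$ tends to $0$ as $r\to\infty$.
\end{definition}

Classical Bondi metrics satisfy \eqref{adm} with $\delta=1$. Since $\delta$ may be decreased, we assume from now on that $\delta\in(0,\frac12)$ is irrational.

We also use the Cartesian coordinates $x^0=u+r$, $x^i=r\theta^i$, the corresponding Minkowski metric $\m$, and the flat derivative $\pr$. The symbols $\pr_u$ and $\pr_r$ always refer to the coordinates $(u,r,\theta)$. Thus $\pr_u$ is the constant vector $(1,0)$, and
\[
L:=\pr_r=\ell^\mu\pr_\mu,\qquad \ell:=(1,\theta),\qquad \lb:=(1,-\theta),\qquad \lb^\mu\pr_\mu=2\pr_u-\pr_r .
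\]
By \eqref{NU}, $L=-\operatorname{grad}u$ is null and geodesic. The tensor $h:=\g-\m$ satisfies
\begin{equation}\label{hL}
h(L,\cdot)=0,\qquad h_{\mu\nu}=O_K(r^{-\delta}).
\end{equation}

\subsubsection{The parallel frame}
Let $\D$ be the Levi-Civita connection of $\g$. By \eqref{hL}, its Christoffel symbols satisfy
\begin{equation}\label{GammaL}
2\Gamma_{\lambda,\mu\nu}\ell^\mu=\pr_rh_{\nu\lambda}-h_{\mu\lambda}\pr_\nu\ell^\mu+h_{\mu\nu}\pr_\lambda\ell^\mu=O_{K-1}(r^{-1-\delta}).
\end{equation}
The right-hand side is integrable in $r$. Hence there is a unique frame $e_a$, $a=0,\dots,3$, with $\D_Le_a=0$ and $e_a^\mu\to\delta_a^\mu$ as $r\to\infty$. It is orthonormal, and its dual coframe is
\[
e^a=dx^a+E^a,\qquad E^a_\mu=O_{K-1}(r^{-\delta}).
\]
Let $\omega^a{}_b$ be the connection forms and $\Rm_{abcd}$ the components of the curvature in this frame. Indices are raised and lowered with $\m$. The functions $e^a(L)$ are constant along $L$, so they equal $\ell^a$. Also $\ell_ae^a=\g(L,\cdot)=\m(L,\cdot)$. Therefore
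\begin{equation}\label{gauge}
\omega(L)=0,\qquad E^a(L)=0,\qquad \ell_aE^a=0 .
\end{equation}
We regard the arrays $E_{a\mu}$, $\omega_{ab\mu}$ and $\Rm_{abcd}$ as tensors on Minkowski space. Then $\Rm$ is a Weyl field for $\m$.

\subsection{Structure equations and Bianchi equations}
The structure equations are
\[
de^a+\omega^a{}_b\wedge e^b=0,\qquad d\omega^a{}_b+\omega^a{}_c\wedge\omega^c{}_b=\tfrac12\Rm^a{}_{bcd}\,e^c\wedge e^d .
\]
Cartan's formula and \eqref{gauge} give
\begin{equation}\label{transL}
\mathcal L_LE^a=\omega^a{}_b\ell^b,\qquad \mathcal L_L\omega_{ab}=\Rm_{abcd}\,\ell^ce^d .
\end{equation}
Set $E_u:=E(\pr_u)$, $\omega_u:=\omega(\pr_u)$ and $\tau^a:=e^a(\pr_u)=\delta^a_0+E_u^a$. Since $[L,\pr_u]=0$,
\begin{equation}\label{transr}
\pr_r(\omega_u)_{ab}=\Rm_{abcd}\,\ell^c\tau^d,\qquad \pr_rE_u^a=(\omega_u)^a{}_b\,\ell^b .
\end{equation}
Cartan's formula for $\pr_u$ gives
\begin{align}
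\begin{split}\label{transu}
\pr_u\omega_{ab}&=d(\omega_u)_{ab}-[\omega_u,\omega]_{ab}+\Rm_{abcd}\,\tau^ce^d,\\
\pr_uE^a&=dE_u^a-(\omega_u)^a{}_b\,e^b+\omega^a{}_b\,\tau^b .
\end{split}
\end{align}
We write $A*B$ for a sum of contractions of $A\otimes B$ by $\m$, with coefficients which are polynomials in $(1+E)^{\pm1}$. In this notation $\omega=1*\pr E$ and $\Rm=1*\pr\omega+\omega*\omega$. The vacuum Bianchi identity $\D^a\Rm_{abcd}=0$ and its consequence $\D^a\D_a\Rm=\Rm*\Rm$ become
\begin{align}
\pr^a\Rm_{abcd}&=E*\pr\Rm+\omega*\Rm,\label{bianchi}\\
\g^{\mu\nu}\pr_\mu\pr_\nu\Rm&=(\pr E,\omega)*\pr\Rm+\pr\omega*\Rm+(\pr E,\omega)*\omega*\Rm+\Rm*\Rm .\label{wave}
\end{align}

\subsection{Schematic notation $\cS^a$}
Let $\Lambda=\Lambda(r,\theta)$ be the Lorentz transformation with $\Lambda\ell=r^{1/2}\ell$ and $\Lambda\lb=r^{-1/2}\lb$ which fixes the vectors tangent to the spheres. For a covariant tensor $T$, let $T^\Lambda:=T(\Lambda\,\cdot,\dots,\Lambda\,\cdot)$. A \emph{null component of weight $j$} of $T$ is obtained by evaluating $T$ on $\ell$, $\lb$ and unit vectors tangent to the spheres, where $j$ is the number of $\ell$'s minus the number of $\lb$'s.

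\begin{definition}
We write $T\in\cS^a_n$ if $T^\Lambda=O_n(r^{-a})$. Equivalently, the null components of weight $j$ of $T$ are $O_n(r^{-a-j/2})$.
\end{definition}

We omit $n$ when its value does not matter. The map $T\mapsto T^\Lambda$ commutes with products and contractions, so $\cS^a*\cS^{a'}\subset\cS^{a+a'}$ as soon as $(1+E)^{\pm1}\in\cS^0$. Note that
\begin{equation}\label{flatclass}
\ell\in\cS^{1/2},\qquad \pr\ell\in\cS^1,\qquad \pr_u\in\cS^{-1/2}.
\end{equation}
We introduce the vectorfields
\[
Y_0:=\pr_y=r\pr_r,\qquad Y_i:=r^{-1/2}\Omega_i\quad(i=1,2,3),\qquad X\in\{\pr_u,Y_0,\dots,Y_3\},
\]
and write $X^{\leq1}\phi:=(\phi,X\phi)$. A quantity is called \emph{universal} if it does not depend on the metrics.

\begin{lemma}\label{boost}
There are universal arrays $A,B=O_\infty(1)$ such that
\[
r^{1/2}(\pr T)^\Lambda=A\cdot XT^\Lambda+B\cdot T^\Lambda .
\]
In particular, $\pr$ maps $\cS^a_n$ to $\cS^{a+1/2}_{n-1}$.
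\end{lemma}

\begin{proof}
The map $r^{1/2}\Lambda$ sends $\ell$ to $\pr_y$, sends $\lb$ to $2\pr_u-r^{-1}\pr_y$, and sends a unit tangent vector to a combination of $Y_1,Y_2,Y_3$. It remains to see that $\Lambda^{-1}X\Lambda=O_\infty(1)$. This is clear for $\pr_u$ and $\pr_y$. For the rotations, we use
\[
\Lambda v=v-\tfrac12(r^{1/2}-1)\,\m(v,\lb)\,\ell-\tfrac12(r^{-1/2}-1)\,\m(v,\ell)\,\lb .
\]
The vector $\Omega_i\ell=-\Omega_i\lb$ is tangent to the spheres. Hence the components of $(\Omega_i\Lambda)v$ are $O(r^{1/2})$, and its $\lb$--component is $O(1)$. This gives $\Lambda^{-1}\Omega_i\Lambda=O_\infty(r^{1/2})$.
\end{proof}

By \eqref{gauge}, $E$ has no component of positive weight. Thus $E\in\cS^\delta_{K-1}$ and $(1+E)^{\pm1}\in\cS^0_{K-1}$. Lemma \ref{boost} and \eqref{flatclass} then give
\begin{equation}\label{background}
E\in\cS^{\delta},\quad \omega\in\cS^{\delta+1/2},\quad \Rm\in\cS^{\delta+1},\quad E_u\in\cS^{\delta-1/2},\quad\omega_u\in\cS^\delta,\quad\tau\in\cS^{-1/2},
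\end{equation}
with $n=K-3$.

\subsection{The linearized equations}
Let $\g,\g'$ be admissible. We identify the two spacetimes through the coordinates $(u,r,\theta)$, and we write $\check T:=T-T'$ for each of the quantities above. The normalized differences are
\[
F:=\big(\check E^\Lambda,\ r^{1/2}\check\omega^\Lambda\big),\qquad W:=r\,\check\Rm^\Lambda .
\]
If $F=0$ at a point, then $\g=\g'$ at that point.

The inverse of \eqref{NU} is $-2(\pr_u+b)\pr_r+V\pr_r^2+\gamma^{AB}\pr_A\pr_B$, and $\gao^{-1}=\sum\Omega_i\otimes\Omega_i$. Hence $r\Box_\g$ has the same principal part as an operator
\begin{equation}\label{defP}
\PP:=-2\pr_u\pr_y+\sum_{i,j=0}^3Y_iG^{ij}Y_j,\qquad G=\operatorname{diag}(0,1,1,1)+H,\qquad H=O_K(r^{-\delta}),
\end{equation}
with $G$ symmetric. Note that the perturbation $H$ does not involve $\pr_u$.

\begin{proposition}\label{linearized}
There is a universal constant $C_0$ with the following property. For each compact $\KK\subset\II$ there is $R$ such that, on $\KK\times[R,\infty)$,
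\begin{equation}\label{system}
|\PP W|+|\pr_yX^{\leq1}F|\leq C_0\big(|X^{\leq1}W|+|X^{\leq1}F|\big).
\end{equation}
On each compact subset of $\MM$, the same inequality holds with some constant.
\end{proposition}

\begin{proof}
Let $\mathbf F:=(E^\Lambda,r^{1/2}\omega^\Lambda)$ and $\mathbf W:=r\Rm^\Lambda$. Multiply the two equations \eqref{transL} by $r$ and $r^{3/2}$, multiply \eqref{wave} by $r^2$, and apply $\Lambda$. By Lemma \ref{boost} and \eqref{flatclass}, the result has the form
\[
\pr_y\mathbf F=Q_1(\mathbf F,\mathbf W),\qquad Q_0(\mathbf F)\cdot X^2\mathbf W=Q_2(X^{\leq1}\mathbf F,X^{\leq1}\mathbf W).
\]
Here the $Q_i$ are polynomials in their arguments and in $(1+E^\Lambda)^{-1}$, with universal coefficients of class $O_\infty(1)$. The operator $Q_0(\mathbf F)\cdot X^2$ is scalar and has the principal part of $\PP$.

Now subtract the same equations for $\g'$, and apply $X$ to the first difference. The commutators $[\pr_y,X]$ are $0$ or $-\frac12X$. By \eqref{background}, the quantities $X^{\leq2}(\mathbf F,\mathbf W)$ of both metrics tend to $0$ as $r\to\infty$. For large $r$, all the resulting coefficients are therefore bounded by a universal constant. So are the coefficients of the first order operator $Q_0(\mathbf F)\cdot X^2-\PP$. On a compact set, they are bounded by continuity.
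\end{proof}

\section{Main theorem}\label{secmain}

\subsection{Statement of the main theorem}

\begin{theorem}[Main theorem, second version]\label{main}
There is a universal constant $\ep_1>0$ and, for each $\delta>0$, an integer $K$ such that the following holds. Let $\g$ and $\g'$ be $(\delta,K)$--admissible metrics on $\MM$ which have the same news and are equal at each point of $C_{u_0}$.
\begin{enumerate}
\item For each compact $\KK\subset\II$ there is $R$ such that $\g=\g'$ on $\KK\times[R,\infty)$.
\item Assume in addition that $\WW=\Sp$. Let $M\geq0$ and $R>\max(3M,R_0)$, and assume that on $\{r\geq R\}$ the metric $\g$ satisfies
\begin{equation}\label{small}
\Big|(r\pr_r,\Omega)^{\leq1}\Big(V-1+\frac{2M}r,\ rb,\ \frac{\gamma}{r^2}-\gao\Big)\Big|+r\Big|\pr_u\Big(V,\frac\gamma{r^2}\Big)\Big|\leq\ep_1\Big(1-\frac{3M}R\Big).
\end{equation}
If $u_1<\infty$, then $\g=\g'$ in the region
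\begin{equation}\label{region}
r>R\Big(\frac{u_1-u_0}{u_1-u}\Big)^2 .
\end{equation}
If $u_1=\infty$, then $\g=\g'$ in $\{r>R\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
On $C_{u_0}$ we only assume the equality of $V$, $b$ and $\gamma$, with no transversal derivative. For classical Bondi metrics, $V$ and $b$ encode the mass aspect and the angular momentum aspect. Condition \eqref{small} is imposed on only one of the two metrics.
\end{remark}

\subsection{Intermediate results}
In Theorems M0--M3, $\g$ and $\g'$ satisfy the hypotheses of Theorem \ref{main}. We denote by
\[
\psi_2=\check\alpha,\qquad\psi_1=\check\beta,\qquad\psi_0=(\check\rho,\check\sigma),\qquad\psi_{-1}=\check{\bb},\qquad\psi_{-2}=\check{\ab}
\]
the usual null components of the Weyl field $\check\Rm$ with respect to $(\lb,\ell)$. The index is the weight.

\begin{thmM0}
On $C_{u_0}$ we have $F=0$ and $\psi_j=0$ for $j\geq-1$. Along each generator of $C_{u_0}$, either $\psi_{-2}$ vanishes identically or $r|\psi_{-2}|$ has a positive limit.
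\end{thmM0}

\begin{thmM1}
Let $a_*>0$. If $K$ is large enough in terms of $\delta$ and $a_*$, then $F,W=O_1(r^{-a_*})$.
\end{thmM1}

\begin{thmM2}
There is a universal constant $a_*>1$ with the following property. If $F,W=O_1(r^{-a_*})$ and $W=0$ on $C_{u_0}$, then for each compact $\KK\subset\II$ there is $R$ such that $F=W=0$ on $\KK\times[R,\infty)$.
\end{thmM2}

\begin{thmM3}
Assume that $\WW=\Sp$, that $u_1<\infty$ and that \eqref{small} holds. If $F=W=0$ on $C_{u_0}$ and the conclusion of Theorem M2 holds, then $F=W=0$ in the region \eqref{region}.
\end{thmM3}

\subsection{Proof of the main theorem}
Take $a_*$ from Theorem M2, and then $K$ from Theorem M1. The component of weight $-2$ of $W$ is $\psi_{-2}$, so Theorem M1 gives $r\psi_{-2}\to0$. By Theorem M0, $F=W=0$ on $C_{u_0}$. Theorem M2 now gives the first statement, and Theorem M3 gives the second one when $u_1<\infty$. When $u_1=\infty$, we apply this to finite values of $u_1$ and let them tend to infinity. \qed

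\subsection{Conclusions}
We say that a property holds \emph{near $\II$} if, for each compact $\KK\subset\II$, it holds on $\KK\times[R,\infty)$ for some $R$. In the following statements, $K$ is as in Theorem \ref{main}.

\begin{corollary}[Inheritance of symmetries]
Let $\g$ be admissible, with $\WW=\Sp$. If $O\in\mathrm O(3)$ preserves the news and the values of $\g$ on $C_{u_0}$, then $O$ is an isometry near $\II$. If these data are axisymmetric, then $\g$ is axisymmetric near $\II$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to $\g'=O^*\g$. For the last claim, take a rotation whose powers are dense in the group of rotations about the axis.
\end{proof}

The next statement was put forward by Papapetrou \cite{Pap}; see the discussion in \cite{AS}.

\begin{corollary}
Let $\g$ be admissible and independent of $u$ for $u$ close to $u_0$. If its news vanishes on $\II$, then $\g$ is independent of $u$ near $\II$.
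\end{corollary}

\begin{proof}
Take for $\g'$ the metric which is independent of $u$ and equals $\g$ for $u$ close to $u_0$.
\end{proof}

Finally, a burst of arbitrary size does not prevent uniqueness outside a fixed tube.

\begin{corollary}
In the setting of Theorem \ref{main}, let $\WW=\Sp$ and $u_1=\infty$. Assume that \eqref{small} holds on $\{r\geq R,\ u\geq u_2\}$ for some $u_2\geq u_0$. Then there is $R'$ such that $\g=\g'$ for all $u\geq u_0$ and $r>R'$.
\end{corollary}

\begin{proof}
The first part of the theorem gives $\g=\g'$ for $u\leq u_2$ and large $r$. We then increase $R_0$ and $R$, and apply the second part starting from $C_{u_2}$.
\end{proof}

\section{Control of the initial cone (Theorem M0)}\label{secM0}

Write $C:=C_{u_0}$. The right-hand side of \eqref{GammaL} involves only the values of $h$ on $C$. The two parallel frames thus agree on $C$, and $\check E=0$ there.

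\medskip\noindent\textbf{Step 1.} The first transversal derivative.

Write $\g'-\g=(u-u_0)k$, so that $k(L,\cdot)=0$. Let $\chi:=\D L=-\D^2u$. This tensor is symmetric and $\chi(L,\cdot)=0$. On $C$ we have
\[
\D_\alpha(\g'-\g)=-L_\alpha k,\qquad \D_\alpha\D_\beta(\g'-\g)=-\chi_{\alpha\beta}k-L_\alpha\D_\beta k-L_\beta\D_\alpha k .
\]
On $C$, the difference of the Ricci tensors is the linearized Ricci tensor of $\g'-\g$ plus a quadratic expression in $L\otimes k$. Every contraction of $L$ with $L$ or $k$ vanishes, so this quadratic expression is a multiple of $L\otimes L$. For a symmetric tensor $v$, twice the linearized Ricci tensor is
\[
\D^\lambda\D_\mu v_{\nu\lambda}+\D^\lambda\D_\nu v_{\mu\lambda}-\Box v_{\mu\nu}-\D_\mu\D_\nu\tr v .
\]
Using $L^\lambda\D_\mu k_{\nu\lambda}=-\chi_\mu^\lambda k_{\nu\lambda}$, we obtain on $C$
\begin{equation}\label{jump}
2\D_Lk+(\tr\chi)k+(\tr k)\chi+L\otimes\zeta+\zeta\otimes L=0\mod L\otimes L,\qquad \zeta:=\D\tr k-\dv k .
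\end{equation}
Both $k$ and $\chi$ descend to $TC/L$, which we identify with the tangent spaces of the spheres. A hat denotes the trace-free part there. Restricting \eqref{jump} to $TC$ gives
\begin{equation}\label{jumpS}
L(\tr k)+\tr\chi\,\tr k=0,\qquad 2\D_L\widehat k+\tr\chi\,\widehat k+\tr k\,\widehat\chi=0 .
\end{equation}
Contracting \eqref{jump} with $L$ gives $\zeta(L)=0$, that is, $L(\tr k)+\chi\cdot k=0$. Together with \eqref{jumpS}, this yields
\[
\tr\chi\,\tr k=2\,\widehat\chi\cdot\widehat k .
\]
Since $\chi_{AB}=\frac12\pr_r\gamma_{AB}$, both $\tr\chi-2/r$ and $|\widehat\chi|$ are $O(r^{-1-\delta})$. For large $r$ we infer
\[
|\tr k|\les r^{-\delta}|\widehat k|,\qquad \big|L(r^2|\widehat k|^2)\big|\les r^{-1-\delta}\,r^2|\widehat k|^2 .
\]
Along a generator, either $\widehat k$ and $\tr k$ vanish for large $r$, or $r|\widehat k|$ has a positive limit. The second case is excluded, because the news agree at $u=u_0$. The linear system \eqref{jumpS} then shows that $k$ vanishes on $TC\times TC$ for all $r>R_0$.

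\medskip\noindent\textbf{Step 2.} The connection and the curvature.

Let $v$ be tangent to $C$. By Step 1, $k(v,\cdot)$ is a multiple of $du$. The difference of the two connections in the direction $v$ is a multiple of $du\wedge k(v,\cdot)$, so it vanishes. Hence $\check\omega(v)=0$.

The two connections therefore have the same curvature in directions tangent to $C$. This means that $\check\Rm(\cdot,\cdot,v,v')=0$ for $v,v'\in\ell^\perp$. For a Weyl field, this is equivalent to $\psi_j=0$ for $j\geq-1$. In particular $\check\Rm(\cdot,\cdot,\ell,\cdot)=0$, and \eqref{transr} gives $\pr_r\check\omega_u=0$. Since $\omega_u$ and $\omega_u'$ tend to $0$ as $r\to\infty$, we get $\check\omega_u=0$. Thus $F=0$ on $C$.

\medskip\noindent\textbf{Step 3.} The last component.

Take the null pair of $\g$ which is orthogonal to the spheres of $C$ and has $e_4=L$. It is also such a pair for $\g'$. In this frame, one of the Bianchi equations is \cite[Section 7.3]{CK}
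\[
\nabla_4\ab+\tfrac12\tr\chi\,\ab=-\nabla\widehat\otimes\bb+(\text{terms in }\rho,\sigma,\bb\text{ and the connection along }C).
\]
By Step 2, the right-hand side is the same for both metrics. The difference of the two components $\ab$ thus solves $\nabla_4A+\frac12\tr\chi\,A=0$. Since the other components of $\check\Rm$ vanish, this difference does not depend on the choice of the null vector conjugate to $L$, and $|A|=|\psi_{-2}|$. As $\tr\chi-2/r$ is integrable, either $A=0$ or $r|A|$ has a positive limit. \qed

\section{Decay of the linearized quantities (Theorem M1)}\label{secM1}

\begin{proposition}\label{step}
Let $a$ be a positive integer multiple of $\delta$, and let $5\leq n\leq K-3$. If $F,W=O_n(r^{-a})$, then $F,W=O_{n-3}(r^{-a-\delta})$.
\end{proposition}

By \eqref{background}, the hypothesis holds with $a=\delta$ and $n=K-3$. Theorem M1 follows by applying the proposition $\lceil a_*/\delta\rceil$ times.

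\begin{proof}
The hypothesis reads
\[
\check E\in\cS^a,\qquad\check\omega\in\cS^{a+1/2},\qquad\check\Rm\in\cS^{a+1},
\]
and it implies $\check E_u\in\cS^{a-1/2}$ and $\check\omega_u\in\cS^a$. By \eqref{background}, the difference of two corresponding quadratic terms gains $r^{-\delta}$. Each of the steps below loses at most one derivative, and we omit the index $n$.

\medskip\noindent\textbf{Step 1.} The curvature.

By \eqref{bianchi} and Lemma \ref{boost},
\[
\pr^a\check\Rm_{abcd}=J_{bcd},\qquad J\in\cS^{a+\delta+3/2}.
\]
The null decomposition of this equation in Minkowski space \cite[Section 7.3]{CK} consists of four Bianchi pairs $(\psi_j,\psi_{j-1})$. We use the first equation of each pair and the second equation of the last one:
\begin{align}
\Big(2\pr_u-\pr_r-\frac{3-j}r\Big)\psi_j&=r^{-1}\mathfrak D\psi_{j-1}+J_{j-1},\qquad -1\leq j\leq2,\label{pair3}\\
\pr_r(r\psi_{-2})&=\mathfrak D\psi_{-1}+rJ_{-1}.\label{pair4}
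\end{align}
Here $\mathfrak D$ stands for first order operators on the unit sphere, and $J_j$ for combinations of the null components of weight $j$ of $J$. We have
\[
\psi_j=O(r^{-a-1-j/2}),\qquad J_{j-1}=O(r^{-a-\delta-1-j/2}).
\]
Since $\delta<\frac12$, \eqref{pair3} gives $\pr_u\psi_j=O(r^{-a-\delta-1-j/2})$ for $j\geq-1$. We integrate from $C_{u_0}$, where $\psi_j=0$ by Theorem M0, and obtain
\[
\psi_j=O(r^{-a-\delta-1-j/2}),\qquad j\geq-1 .
\]

Next, \eqref{pair4} gives $\pr_r(r\psi_{-2})=O(r^{-a-\delta})$. Recall that $a+\delta\neq1$, because $\delta$ is irrational. If $a+\delta<1$, integration from $r=R_0+1$ yields $\psi_{-2}=O(r^{-a-\delta})$. If $a+\delta>1$, integration from infinity yields
\[
\psi_{-2}=r^{-1}\mathfrak a(u,\theta)+O(r^{-a-\delta}),
\]
with $\mathfrak a$ continuous and trace-free. We claim that $\mathfrak a=0$.

Indeed, $\Rm$ is the linearized Riemann tensor of $h$ plus terms $E*\pr^2E+\pr E*\pr E$. The difference of the latter belongs to $\cS^{a+\delta+1}$, so its component of weight $-2$ is $o(r^{-1})$. In the linear part, every term with a radial or angular derivative is $O(r^{-1-\delta})$ by \eqref{hL}. Therefore
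\[
r\psi_{-2}=-2r^{-1}\pr_u^2\check\gamma+o(1),
\]
locally uniformly on $\II$. Take the trace-free part, integrate over any interval in $u$, and let $r\to\infty$. Since the news agree, the integral of $\mathfrak a$ over this interval vanishes. This proves the claim, and in both cases
\begin{equation}\label{Rgain}
\check\Rm\in\cS^{a+\delta+1}.
\end{equation}

\medskip\noindent\textbf{Step 2.} The components $\check\omega_u$ and $\check E_u$.

We use the following elementary fact. If $\phi=O(r^{-\delta})$ and $\pr_r\phi=O(r^{-1-s})$ for some $s\in\mathbb R$, then $\phi=O(r^{-s})$. This is trivial for $s\leq0$, and follows by integration from infinity for $s>0$. It applies to the null components of $\check\omega_u$ and $\check E_u$, whose Cartesian components are $O(r^{-\delta})$.

By \eqref{transr}, \eqref{flatclass}, \eqref{background} and \eqref{Rgain},
\[
\pr_r\check\omega_u=\check\Rm(\cdot,\cdot,\ell,\tau)+\Rm'(\cdot,\cdot,\ell,\check E_u)\in\cS^{a+\delta+1}.
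\]
Hence $\check\omega_u\in\cS^{a+\delta}$. Then $\pr_r\check E_u=\check\omega_u\ell\in\cS^{a+\delta+1/2}$, and so $\check E_u\in\cS^{a+\delta-1/2}$.

\medskip\noindent\textbf{Step 3.} The connection and the frame.

Take the difference of the first equation in \eqref{transu}. Its linear terms are $d\check\omega_u$ and $\check\Rm(\cdot,\cdot,\pr_u,\cdot)$. They lie in $\cS^{a+\delta+1/2}$ by Step 2, Lemma \ref{boost} and \eqref{Rgain}. The other terms lie in the same class by \eqref{background}. Since $\check\omega=0$ on $C_{u_0}$, integration in $u$ gives $\check\omega\in\cS^{a+\delta+1/2}$.

In the second equation of \eqref{transu}, the linear terms are $d\check E_u$, $\check\omega_u$ and $\check\omega^a{}_0$. They now lie in $\cS^{a+\delta}$, and so do the other terms. Since $\check E=0$ on $C_{u_0}$, we conclude that $\check E\in\cS^{a+\delta}$.
\end{proof}

\section{Weighted estimates (Theorem M2)}\label{secM2}

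In this section, integrals are taken over $\{u\geq u_0\}$ with the measure $du\,dy\,d\sigma_{\Sp}$, and $\|\cdot\|$ is the corresponding $L^2$ norm. All the vectorfields $X$ are divergence free for this measure.

\subsection{An $r^p$--weighted estimate with a large parameter}
Let $\kappa\in C^\infty(\Sp)$ be nonnegative. For $p,c,\lambda>0$ we define
\begin{equation}\label{weight}
f:=r^{-1/2}+c\,(u-u_0+\kappa(\theta)),\qquad \varphi:=\tfrac p2\,y-\lambda f,\qquad\text{so that}\quad e^{2\varphi}=r^pe^{-2\lambda f}.
\end{equation}

\begin{proposition}\label{carleman}
There is a universal constant $C_1$ with the following property. Let $\KK_1\subset\II$ be compact, let $p\geq256$, let $c$ be small enough in terms of $\g$, $\KK_1$ and $\kappa$, and let $\lambda\geq p/c$. Then
\begin{equation}\label{carl}
p\,\|e^\varphi X^{\leq1}\psi\|^2\leq C_1\|e^\varphi\PP\psi\|^2
\end{equation}
for every $C^2$ function $\psi$ which has compact support in $\KK_1\times[c^{-2},\infty)$ and vanishes on $C_{u_0}$.
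\end{proposition}

\begin{proof}
Let $w:=e^\varphi\psi$ and $\ep:=c^{2\delta}\geq c$. The constants in $O(\cdot)$ may depend on $\g$, $\KK_1$ and $\kappa$, but not on $p$, $c$ or $\lambda$.

\medskip\noindent\textbf{Step 1.} The conjugated operator.

Set
\[
\mu:=\pr_y\varphi=\tfrac p2+\tfrac\lambda2r^{-1/2},\qquad \nu:=-\pr_u\varphi=c\lambda .
\]
On the support of $w$ we have $r^{-1/2}\leq c$, and hence
\begin{equation}\label{munu}
128\leq\mu\leq\nu,\qquad-\tfrac12\mu\leq\mu_y\leq0,\qquad \nu r^{-1/2}\leq2c\mu .
\end{equation}
In particular $Y_i\varphi=-\nu r^{-1/2}\Omega_i\kappa=O(\ep\mu)$ for $i=1,2,3$. Also $H=O(\ep)$ in \eqref{defP}. Therefore $\xi^j:=\sum_iG^{ij}Y_i\varphi=O(\ep\mu)$ for $j=0,\dots,3$. These bounds hold for the first two $X$--derivatives as well. A direct computation gives
\[
e^\varphi\PP\psi=\PP w+2Sw+Nw,
\]
where
\[
S_0:=\mu\pr_u-\nu\pr_y,\qquad S:=S_0-\xi^jY_j,\qquad N:=2\mu\nu+\xi^jY_j\varphi-Y_j\xi^j .
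\]
We have $\dv S=O(\ep\mu)$ and $X^{\leq1}(N-2\mu\nu)=O(\ep\mu^2)$.

Let $|Y'w|^2:=\sum_{i=1}^3|Y_iw|^2$ and $|Yw|^2:=w_y^2+|Y'w|^2$. We introduce the density
\[
\EE:=\mu w_u^2+\frac{\nu^2}\mu w_y^2+\nu|Y'w|^2+\mu\nu^2w^2 .
\]
Since $\mu\leq\nu$,
\begin{equation}\label{controlE}
\nu|Yw|^2+\mu|w_u||Yw|\leq2\EE .
\end{equation}

\medskip\noindent\textbf{Step 2.} Two identities.

Write $\PP=X_\alpha B^{\alpha\beta}X_\beta$ with $B$ symmetric. Then $B^{uu}=0$ and $B^{uy}=-1$. Integration by parts gives
\[
\int\PP w\,Sw=\int\tfrac12\big(SB^{\alpha\beta}+B^{\alpha\beta}\dv S\big)X_\alpha w\,X_\beta w-B^{\alpha\beta}X_\beta w\,[X_\alpha,S]w .
\]
There is no boundary term on $C_{u_0}$, because $B^{uu}=0$ and $w$ and $Yw$ vanish there. We have
\[
[\pr_u,S_0]=0,\qquad[\pr_y,S_0]=\mu_y\pr_u,\qquad[Y_i,S_0]=-\tfrac\nu2Y_i\quad(i=1,2,3).
\]
The terms which contain neither $H$ nor $\xi$ thus add up to $\mu_yw_u^2+\frac\nu2|Y'w|^2$. Each of the other terms is $O(\ep)(\nu|Yw|^2+\mu|w_u||Yw|)$, hence $O(\ep\EE)$ by \eqref{controlE}. Moreover,
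\[
\int Nw\,Sw=-\frac12\int(SN+N\dv S)w^2=\int\nu^2\mu_yw^2+O(\ep\EE).
\]
Altogether,
\begin{equation}\label{id1}
\int e^\varphi\PP\psi\;Sw=\int2(Sw)^2+\mu_yw_u^2+\frac\nu2|Y'w|^2+\nu^2\mu_yw^2+O(\ep\EE).
\end{equation}
Next we multiply by $\nu w$ and use $2\int wSw=-\int(\dv S)w^2$. This gives
\begin{equation}\label{id2}
\int e^\varphi\PP\psi\;\nu w=\int2\nu w_uw_y-\nu|Y'w|^2+2\mu\nu^2w^2+O(\ep\EE).
\end{equation}

\medskip\noindent\textbf{Step 3.} Positivity.

We add $\frac38$ times \eqref{id2} to \eqref{id1}, and substitute $\nu w_y=\mu w_u-S_0w$. By \eqref{munu}, the integrand on the right is at least
\[
2(Sw)^2+\frac\mu4w_u^2-\frac34w_u\,S_0w+\frac\nu8|Y'w|^2+\frac14\mu\nu^2w^2+O(\ep\EE).
\]
We now use the three inequalities
\begin{gather*}
\frac34|w_u\,S_0w|\leq\frac\mu8w_u^2+\frac9{8\mu}(S_0w)^2,\qquad \frac{\nu^2}\mu w_y^2\leq2\mu w_u^2+\frac2\mu(S_0w)^2,\\
\frac1\mu(S_0w)^2\leq\frac2\mu(Sw)^2+O(\ep^2\EE).
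\end{gather*}
They show that this integrand is at least $(Sw)^2+\frac1{32}\EE+O(\ep\EE)$. On the left, we have
\[
|e^\varphi\PP\psi|\,\big(|Sw|+\nu|w|\big)\leq\tfrac12|e^\varphi\PP\psi|^2+(Sw)^2+\nu^2w^2,\qquad \nu^2w^2\leq\tfrac1{128}\EE .
\]
For $c$ small enough, we obtain $\int\EE\leq32\|e^\varphi\PP\psi\|^2$.

Finally, $e^\varphi X\psi=Xw-(X\varphi)w$, and $|X\varphi|\leq\nu$ for small $c$. Hence $e^{2\varphi}|X^{\leq1}\psi|^2$ is bounded by a universal multiple of $\EE/\mu$. Since $\mu\geq p/2$, this proves \eqref{carl}.
\end{proof}

The transport equations are handled by the same weight. If $\phi$ has compact support, then $\int e^{2\varphi}\phi\,\pr_y\phi=-\int\mu e^{2\varphi}\phi^2$, and so
\begin{equation}\label{carltrans}
\tfrac p2\,\|e^\varphi\phi\|\leq\|e^\varphi\pr_y\phi\| .
\end{equation}

\subsection{End of the proof of Theorem M2}
Let $\KK\subset\II$ be compact. Translations in $u$ and dilations of $(u,r)$, with the corresponding rescaling of the metrics, preserve the hypotheses. We may thus assume that $u_0=0$, $u_1>1$, and $u\leq T_1<1$ on $\KK$. Fix $T_1<T_2<T_3<1$. Choose $\kappa\geq0$ which vanishes on the projection of $\KK$ to $\WW$ and is at least $1$ outside a compact subset of $\WW$. Then $\KK_1:=\{u\geq0,\ u+\kappa\leq T_3\}$ is a compact subset of $\II$, and
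\[
\{f\leq cT_3\}\subset\KK_1\times[c^{-2},\infty).
\]
We take $c$ so small that Proposition \ref{carleman} and \eqref{system} apply on this set.

Let $\zeta$ be a smooth function of $f$ which equals $1$ for $f\leq cT_2$ and $0$ for $f\geq cT_3$. Let $\zeta_n(y)$ be the translates of a fixed cutoff, equal to $1$ for $y\leq n$ and $0$ for $y\geq n+1$. Set
\[
\Xi:=\zeta\zeta_n,\qquad\mathcal U:=|X^{\leq1}W|+|X^{\leq1}F| .
\]
The first two $X$--derivatives of $\Xi$ are bounded independently of $n$ and $\lambda$. We apply \eqref{carl} to $\Xi W$, which vanishes on $C_{u_0}$, and \eqref{carltrans} to $\Xi X^{\leq1}F$. By \eqref{system},
\[
\|e^\varphi\,\Xi\,\mathcal U\|\leq C_2\,p^{-1/2}\|e^\varphi\,\Xi\,\mathcal U\|+C\|e^\varphi\mathcal U\|_{L^2(\operatorname{supp}d\Xi)} .
\]
Here $C_2$ is universal, and $C$ does not depend on $n$ or $\lambda$.

We now fix the universal numbers $p:=\max(256,4C_2^2)$ and $a_*:=\frac p2+1$. The first term on the right is absorbed. By assumption, $r^{p/2}\mathcal U$ is square integrable on $\KK_1\times[c^{-2},\infty)$. Since $e^\varphi\leq r^{p/2}$, the contribution of $d\zeta_n$ tends to $0$ as $n\to\infty$. On the support of $d\zeta$ we have $f\geq cT_2$. Hence, for each $T<T_2$,
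\[
e^{-\lambda cT}\|r^{p/2}\mathcal U\|_{L^2(\{f\leq cT\})}\leq C'e^{-\lambda cT_2},
\]
with $C'$ independent of $\lambda$. Letting $\lambda\to\infty$, we get $F=W=0$ on $\{f<cT_2\}$. This set contains $\KK\times[R,\infty)$ for large $R$. \qed

\section{Extension argument (Theorem M3)}\label{secM3}

\subsection{Pseudoconvexity}

\begin{lemma}\label{pseudo}
Assume \eqref{small}, with $\ep_1$ small enough. Let $c>0$ and $f:=r^{-1/2}+c(u-u_0)$. On $\{r\geq R\}$ we have $\g(\D f,\D f)>0$, and $\D^2f(v,v)<0$ for every null vector $v\neq0$ with $v(f)=0$.
\end{lemma}

\begin{proof}
Let $\eta:=1-3M/R$ and $\ep:=\ep_1\eta$. We have $\frac14\leq V\leq2$, so $\g(\D f,\D f)=\frac14Vr^{-3}+cr^{-3/2}>0$.

Since $Lf\neq0$, the vector $v$ is not a multiple of $L$. Thus $v(u)\neq0$, and we may parametrize the null geodesic tangent to $v$ by $u$. A prime denotes $d/du$. Let $z:=1/r$. At the given point $f'=0$, so $z'<0$, and it suffices to show that $(z^{1/2})''<0$. This means
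\begin{equation}\label{goal}
z''<\frac{(z')^2}{2z}.
\end{equation}

Set $U:=z^2V$ and $\widetilde\gamma:=z^2\gamma$. The Hamiltonian of the conformal metric $z^2\g$ is
\[
\pi_z(\pi_u+b^A\pi_A)+\tfrac12U\pi_z^2+\tfrac12\widetilde\gamma^{AB}\pi_A\pi_B .
\]
Let $q^A:=\widetilde\gamma^{AB}\pi_B/\pi_z$ and $Q:=\widetilde\gamma(q,q)$. Along a null geodesic we have $\theta'=b+q$ and $2z'=U-Q$. With $\mathcal D:=\pr_u+\mathcal L_b$, Hamilton's equations give
\begin{align*}
Q'={}&-(\mathcal D\widetilde\gamma)(q,q)-z'\,\pr_z\widetilde\gamma(q,q)-q(U)\\
&+Q\big(2\widetilde\gamma(\pr_zb,q)+\pr_zU-\pr_z\widetilde\gamma(q,q)\big).
\end{align*}
Since $U'=\mathcal DU+q(U)+z'\pr_zU$, we obtain
\begin{align}
\begin{split}\label{zpp}
z''={}&\tfrac14(U-3Q)\pr_zU+\tfrac12\mathcal DU+q(U)+\tfrac12(\mathcal D\widetilde\gamma)(q,q)\\
&+\tfrac14(U+Q)\,\pr_z\widetilde\gamma(q,q)-Q\,\widetilde\gamma(\pr_zb,q).
\end{split}
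\end{align}
By \eqref{small}, with universal constants,
\begin{gather*}
\pr_zU=2z(1-3Mz)+O(\ep z),\qquad\mathcal DU=O(\ep z^3),\qquad\Omega U=O(\ep z^2),\\
\mathcal D\widetilde\gamma=O(\ep z),\qquad\pr_z\widetilde\gamma=O(\ep/z),\qquad\pr_zb=O(\ep).
\end{gather*}
As $z'<0$, we have $Q\geq U\geq z^2/4$. Then \eqref{zpp} yields
\[
z''\leq-\eta zQ+O(\ep Q^2/z).
\]
Finally, $Q=U-2z'$ gives $Q^2\leq8(z')^2+2U^2\leq8(z')^2+4z^2Q$. Hence
\[
z''\leq-\eta zQ+O(\ep)\big(zQ+(z')^2/z\big),
\]
which implies \eqref{goal} if $\ep_1$ is small enough.
\end{proof}

We use H\"ormander's local Carleman estimate \cite[Sections 28.2--28.3]{Hor} in the following form.

\begin{proposition}\label{hormander}
Let $\g$ be a smooth Lorentzian metric and $f$ a smooth function near a point $P$. Assume that, at $P$, we have $\g(\D f,\D f)\neq0$ and $\D^2f(v,v)<0$ for all null $v\neq0$ with $v(f)=0$. Then there are a ball $\mathcal B$ centered at $P$ and a smooth function $\Phi$ such that
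\[
\Phi(P)=0,\qquad d\Phi(P)=-df(P),\qquad\Phi<0\ \text{ on }\ \big(\overline{\mathcal B}\cap\{f\geq f(P)\}\big)\setminus\{P\},
\]
and such that, for all large $\lambda$ and all $\psi\in C_c^\infty(\mathcal B)$,
\[
\lambda^{1/2}\|e^{\lambda\Phi}(\psi,\pr\psi)\|_{L^2}\les\|e^{\lambda\Phi}\Box_\g\psi\|_{L^2}.
\]
\end{proposition}

By Friedrichs' mollifier lemma, the estimate extends to all $\psi\in H^1$ with compact support in $\mathcal B$ and $\Box_\g\psi\in L^2$.

\subsection{End of the proof of Theorem M3}
Let $c:=R^{-1/2}(u_1-u_0)^{-1}$, and let $f$ be as in Lemma \ref{pseudo}. The region \eqref{region} is $\{f<R^{-1/2}\}$. Suppose that it meets the support $\Sigma$ of $(F,W)$.

For $f_1<R^{-1/2}$, the set $\Sigma\cap\{f\leq f_1\}$ lies in $\{r>R\}$ and stays away from $u=u_1$. By the conclusion of Theorem M2, it is compact. Hence $f$ attains its minimum over $\Sigma$ at a point $P$ with $r(P)>R$.

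If $P\in C_{u_0}$, we extend $\g$ smoothly to $u<u_0$ near $P$, and we extend $F$ and $W$ by zero. The extensions are Lipschitz, because $F=W=0$ on $C_{u_0}$. Since $C_{u_0}$ is null and $L$ is tangent to it, neither $\Box_\g W$ nor $L\pr F$ has a singular part on $C_{u_0}$. In all cases, Proposition \ref{linearized} gives, near $P$,
\[
|\Box_\g W|+|L(F,\pr F)|\les\mathcal U,\qquad\mathcal U:=|(W,\pr W)|+|(F,\pr F)|,
\]
and $\mathcal U=0$ on $\{f<f(P)\}$.

By Lemma \ref{pseudo}, Proposition \ref{hormander} applies at $P$. Since $Lf\neq0$, we may shrink $\mathcal B$ so that $L\Phi\neq0$ on $\overline{\mathcal B}$. As in \eqref{carltrans}, we then have $\lambda\|e^{\lambda\Phi}\phi\|_{L^2}\les\|e^{\lambda\Phi}L\phi\|_{L^2}$ for large $\lambda$ and $\phi$ compactly supported in $\mathcal B$.

Let $\zeta\in C^\infty_c(\mathcal B)$ be nonnegative and equal to $1$ near $P$. We apply the two estimates to $\zeta W$ and to $\zeta(F,\pr F)$. For large $\lambda$, we obtain
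\[
\|e^{\lambda\Phi}\zeta\,\mathcal U\|_{L^2}\les\|e^{\lambda\Phi}\mathcal U\|_{L^2(\operatorname{supp}d\zeta)} .
\]
On $\operatorname{supp}d\zeta\cap\{f\geq f(P)\}$, we have $\Phi\leq-s$ for some $s>0$. Letting $\lambda\to\infty$, we find that $\zeta\,\mathcal U=0$ on $\{\Phi>-s\}$. So $F$ and $W$ vanish near $P$, which contradicts $P\in\Sigma$. \qed

\end{document}
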